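# Persistent Cusps and Flattening Corners in Vortex Patches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the evolution of a corner of an Euler vortex patch on a fixed time interval $(0,T]$, for every angle that is not a multiple of $90^\circ$. An acute corner becomes a cusp bounded by two $C^1$ arcs, of width comparable to $r|\ln r|^{-\beta}$ at distance $r$ from the tip. An obtuse corner flattens at a rate of the same form. The exponent $\beta>2$ is determined by the angle. This proves the conjecture of Cohen and Danchin at fixed times, with the sharp rate. We also show that fixed-time cusp formation can fail for corners defined only through densities, and that a $C^1$ patch can develop a corner in finite time.

## 1 Introduction

We study the two-dimensional Euler equations
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega. \tag{1.1}$$
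By Yudovich's theorem [Y], bounded and compactly supported data have a unique global solution, which is transported by an area-preserving flow $X_t$. A *vortex patch* is a solution with datum $\omega_0=\mathbf 1_{\Omega_0}$.

**• Boundary regularity**

A $C^{1,\gamma}$ boundary stays $C^{1,\gamma}$ for all time, by the theorems of Chemin [Ch] and Bertozzi–Constantin [BC]. Danchin [D1] proved that a boundary which is smooth outside a closed set stays smooth outside the image of that set. This leaves open what happens at a corner, where $\nabla u$ is initially unbounded.

**• Corners**

The simulations in [CS, CD] indicate that acute corners close and obtuse corners flatten at once. Cohen and Danchin [CD] conjectured that an acute corner turns into a cusp of order one with logarithmic sharpness.

Elgindi and Jeong [EJ] derived an effective system in the variable $\tau=t|\ln r|$. Elgindi and Jo [EJo] showed that its angle closes. They deduced that the density of the true patch in a ball of radius $r$ about the tip tends to zero *along a sequence of times $t(r)\to0$*, with a doubly logarithmic bound. Their theorem gives no information at a fixed $t>0$. In [EJo, §4] they ask:

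1. whether the density vanishes for all $t>0$, or at least for all $t$ in a fixed interval;
2. whether the two sides are $C^1$ arcs with a common tangent;
3. whether the direction of the tip jumps in a pointwise sense.

**• Goal of this paper**

We answer these three questions on a fixed time interval, find the exact rate, and treat obtuse and reflex angles as well. The length of the interval depends on the patch. We do not prove persistence for all time (see Section 6).

### 1.1 Main theorems

We identify $\mathbb R^2$ with $\mathbb C$ and always work in the frame of the particle that starts at $0$. Thus
$$\Phi_t=X_t-X_t(0),\qquad \Omega(t)=\Phi_t(\Omega_0),\qquad G(t,r)=\frac{|\Omega(t)\cap B_r|}{|B_r|}.$$
Let $\mathcal S=\{|\arg z|<\alpha/2\}$ and $\langle\tau\rangle=1+\tau$. We write $f\asymp g$ when $cg\le f\le Cg$.

**Definition 1.1.** A bounded open set $\Omega_0$ has a *density corner* of angle $\alpha$ at $0$ if $|(\Omega_0\Delta\mathcal S)\cap B_r|=o(r^2)$. It has a *regular corner* if, near $0$, it is the region swept counterclockwise from an arc $\Gamma_-$ to an arc $\Gamma_+$, where $\Gamma_\pm$ is $C^{1,\gamma_0}$ up to $0$ for some $\gamma_0\in(0,1)$ and leaves $0$ in the direction $e^{\pm i\alpha/2}$.

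The first notion is the one used in [EJo]. Neither notion involves any symmetry, or any regularity away from $0$.

Fix $\alpha\in(0,2\pi)\setminus\{\frac\pi2,\pi,\frac{3\pi}2\}$. Let $\alpha_\infty\in\{0,\pi,2\pi\}$ be the multiple of $\pi$ nearest to $\alpha$. Define $\beta=\beta(\alpha)=\lim_{\tau\to\infty}\tau|\phi'(\tau)|$, where
$$\phi''+\frac{\phi'}\tau=\frac{\sinh\phi}{\pi^2\cosh^3\phi},\qquad \tanh\phi(0)=\cos\alpha,\qquad\phi'(0)=0. \tag{1.2}$$
In Section 2 we show that $2<\beta<2/|\cos\alpha|$ and that $\beta\to\infty$ as $\cos\alpha\to0$. There we also define the effective angles $\Theta_\pm(\tau)$ and their limiting bisector $A_\infty$.

**Theorem 1 (Regular corners).** *Let $\Omega_0$ have a regular corner of angle $\alpha$. There are $T,r_0>0$ such that, for $0<t\le T$,*
$$\Omega(t)\cap B_{r_0}=\{re^{i\theta}:0<r<r_0,\ \theta_-(t,r)<\theta<\theta_+(t,r)\},$$
*and the following statements hold.*

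*(i) Uniformly in $t$ and $r$,*
$$|\theta_+-\theta_--\alpha_\infty|\asymp(1+t|\ln r|)^{-\beta}.$$

*(ii) Each side is a $C^1$ arc up to the tip, and its unit tangent has modulus of continuity $C_t|\ln\delta|^{1-\beta}$. The two sides meet at the angle $\alpha_\infty$.*

*(iii) The bisector at the tip, $\lim_{r\to0}\frac12(\theta_++\theta_-)$, tends to $A_\infty$ as $t\to0^+$. Here $\frac\pi4<|A_\infty|<\frac\pi2$, and $A_\infty$ has the sign of $-\sin2\alpha$.*

*(iv) As $(t,r)\to(0,0)$, with no restriction on $\tau=t|\ln r|$,*
$$\theta_\pm-\Theta_\pm(\tau)\to0,\qquad\frac{\theta_+-\theta_--\alpha_\infty}{\Theta_+(\tau)-\Theta_-(\tau)-\alpha_\infty}\to1.$$

In particular, an acute corner is a cusp at every $t\in(0,T]$, and it jumps clockwise by an angle between $45^\circ$ and $90^\circ$. For acute angles the density statement needs no boundary regularity.

**Theorem 2 (Rough corners).** *For $0<\alpha<\pi/2$ there is a line $\mathcal L_\alpha$, meeting $\overline{\mathcal S}$ only at $0$, with the following property. Suppose that $\Omega_0$ has a density corner of angle $\alpha$ and that, near $0$, it is disjoint from some open double cone around $\mathcal L_\alpha$. Then there is $T>0$ such that, for every $t\in(0,T]$,*
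$$G(t,r)=|\ln r|^{-\beta+o(1)}\qquad\text{as }r\to0.$$

The cone condition holds automatically when the corner is bounded by two curves that have tangents at $0$. It cannot be dropped: for general density corners, the first question above has a negative answer.

**Theorem 3 (A counterexample).** *For $0<\alpha<\pi/2$ there are $T>0$ and a bounded simply connected domain, with boundary smooth away from $0$ and a density corner of angle $\alpha$ at $0$, such that $\limsup_{r\to0}G(t,r)=1$ for a dense $G_\delta$ set of times $t\in(0,T)$.*

Reversing time in Theorem 1 produces a singularity.

**Corollary 4 (Corner formation).** *For every $s>0$ there are $T>0$ and a simply connected patch with the following property. For $0\le t<T$ its boundary is a $C^1$ Jordan curve whose unit tangent has modulus of continuity $C_t|\ln\delta|^{-s}$. At $t=T$ it has an obtuse corner.*

### 1.2 Some related works

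- **Cusps and corners.** Danchin [D2] proved that regular cusps persist. Cusp formation under symmetry assumptions was obtained in [HP, EJ], and the bending of corners in [JJ].
- **Endpoint regularity.** Kiselev and Luo [KL] proved ill-posedness of $C^2$ patches. Lee [L] proved that a boundary with tangent modulus $|\ln\delta|^{-s}$, $s>3$, stays $C^1$ for a short time, and raised the question of finite-time singularities. Corollary 4 shows that his result cannot be made global for any $s$.
- **Right angles.** Huang, Tong and Zheng [HTZ] constructed rotating patches with $90^\circ$ corners.

### 1.3 Heuristics of proof

Near the tip, the velocity is a linear strain, which varies slowly with the scale, plus an error $O(|z|)$. A Gronwall argument in the spirit of [EJo] compares the strain with the effective one for $\tau\le c|\ln t|$.

For larger $\tau$ we no longer compare the two patches. We use instead that a linear strain preserves areas and wedge products of tangent vectors. If lengths along the patch have grown by a factor $K$, then its opening is within $O(K^{-2})$ of $\alpha_\infty$. Since $K\asymp\tau^{\beta/2}$, all the remaining scales together contribute only $O(t^{-1}|\ln t|^{1-\beta})$ to the strain. A Pohozaev identity gives $\beta>2$, which makes this error integrable in time, and the estimates close.

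### 1.4 Outline of the paper

Section 2 treats the effective system. Section 3 contains the perturbation estimates and the proof of Theorem 2. Theorem 1 and Corollary 4 are proved in Section 4, and Theorem 3 in Section 5.

## 2 The Effective System

We write the system of [EJ, EJo] for a strain $\mu(\tau)\in\mathbb C$ and two vectors $Z_\pm=|Z_\pm|e^{i\Theta_\pm}$:
$$\tau Z_\pm'=\mu\overline{Z_\pm},\qquad\mu'=-\frac i{2\pi}\int_{\Theta_-}^{\Theta_+}e^{2i\theta}\,d\theta,\qquad Z_\pm(0)=e^{\pm i\alpha/2},\quad\mu(0)=0. \tag{2.1}$$
Put $\Theta_\pm=A\pm B$. The first equation preserves wedge products, so
$$|Z_+||Z_-|\sin2B=\sin\alpha. \tag{2.2}$$

### 2.1 The exponent and the angle jump

**Proposition 2.1.** *System (2.1) has a global solution with the following properties.*

*(a) The angle $2B$ tends monotonically to $\alpha_\infty$, and $|\sin2B|\asymp\langle\tau\rangle^{-\beta}$. Moreover $|\mu|\le\frac12\min(\tau,\beta)$ and $|\mu'|\le C\langle\tau\rangle^{-\beta}$.*

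*(b) $\tau^{-\beta/2}|Z_\pm|\to k_\pm\in(0,\infty)$.*

*(c) $2<\beta<2/|\cos\alpha|$, and $\beta\to\infty$ as $\cos\alpha\to0$.*

*(d) $A\to A_\infty$, where $A_\infty$ has the size and sign stated in Theorem 1(iii).*

For acute angles, the formula for $A'$ below and the argument giving $\beta>1$ are due to [EJo].

*Proof.* The nonlinearity in (1.2) is bounded and Lipschitz, so $\phi$ exists globally. Define $B$ continuously by $2B(0)=\alpha$ and $\cos2B=\tanh\phi$. Set
$$A=-\frac1{2\pi}\int_0^\tau\sin2B\cos2B,\qquad p=\tau\phi',\qquad q=-\frac\tau\pi\sin2B,\qquad\mu=\tfrac12e^{2iA}(p+iq).$$
Differentiation gives
$$2\tau\Theta_\pm'=q\cos2B\mp p\sin2B,\qquad p'=2qA',\qquad q'=-\tfrac1\pi\sin2B-2pA'.$$
The last two identities say that $\mu'=-\frac i{2\pi}e^{2iA}\sin2B$. Hence (2.1) holds once we define $|Z_\pm|$ by
$$2\tau(\ln|Z_\pm|)'=p\cos2B\pm q\sin2B,\qquad |Z_\pm(0)|=1. \tag{2.3}$$

By the oddness of (1.2), we may assume $\phi(0)>0$ in the estimates. Then $\phi$ and $p$ increase, and $p'=\pi^{-2}\tau\operatorname{sech}^2\phi\tanh\phi$. If $p\le1$ for all $\tau$, then $\phi\le C+\ln\tau$ and $p'\ge c/\tau$ for $\tau\ge1$, which is absurd. So eventually $p\ge1+\delta$ for some $\delta>0$, and then $p'\le C\tau^{-1-2\delta}$.

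It follows that $p=\beta+O(\tau^{-2\delta})$ and that $\phi-\beta\ln\tau$ converges. Thus $|\sin2B|=\operatorname{sech}\phi\asymp\langle\tau\rangle^{-\beta}$, $q\to0$, and $A$ converges. The right side of (2.3) is $\beta+O(\tau^{-2\delta})$, which gives (b).

Next we have the Pohozaev identity
$$(p^2+q^2)'=\frac{2\tau}{\pi^2}\sin^22B=2p'\coth\phi.$$
So $2|\mu|$ increases to $\beta$. Together with the formula for $\mu'$, this completes (a). Integrating the identity and using $1<\coth\phi<1/|\cos\alpha|$, we find $2\beta<\beta^2<2\beta/|\cos\alpha|$. Also $\beta\ge|q(\tau)|$ for every $\tau$, and $|q(\tau)|\to\tau/\pi$ as $\phi(0)\to0$. This proves (c).

The sign in (d) is clear. Since $|A'|$ depends only on $|\phi|$, we may take $\alpha$ acute. Use $\varphi=-2A$ as the independent variable. Integrating $\mu'$ gives
$$q=2\operatorname{Im}(\mu e^{-2iA})=-\int_0^\varphi\frac{\cos(\varphi-\varphi')}{\cos2B(\varphi')}\,d\varphi'.$$
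The right side is negative for $0<\varphi\le\pi/2$. It is positive at $\varphi=\pi$, because $1/\cos2B$ is strictly decreasing. Since $q\le0$ and $q(\infty)=0$, we conclude that $\pi/2<\varphi(\infty)<\pi$. ∎

Suppose that $\alpha$ is acute. Every solution of $\tau Z'=\mu\bar Z$ is a real combination $c_+Z_++c_-Z_-$, and $\tau^{-\beta/2}Z\to(c_+k_++c_-k_-)e^{iA_\infty}$. Define
$$\mathcal L_\alpha=\{c_+e^{i\alpha/2}+c_-e^{-i\alpha/2}:c_+k_++c_-k_-=0\}.$$
This line meets $\overline{\mathcal S}$ only at $0$. For unit vectors $Z(0)$ outside an open double cone around $\mathcal L_\alpha$, we have uniformly
$$|Z(\tau)|\asymp\langle\tau\rangle^{\beta/2}. \tag{2.4}$$
The solutions $Z_\pm$ satisfy (2.4) for all the angles $\alpha$ under consideration.

### 2.2 Stability of expanding solutions

**Lemma 2.2.** *Let $Z$ solve $\tau Z'=\mu\bar Z$ and satisfy $|Z(0)|=1$ and (2.4). Let $\sigma\ge0$ and $n(s)=\mu(s\sigma)/s$. Suppose that $\zeta\ne0$ satisfies $|\dot\zeta-n\bar\zeta|\le g|\zeta|$ on $[0,t]$. Put*
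$$y(s)=\arg\zeta(s)-\arg Z(s\sigma),\qquad\|g\|_*=\sup_{s\le t}\int_0^s\frac{\langle s'\sigma\rangle^\beta}{\langle s\sigma\rangle^\beta}g(s')\,ds'\le\int_0^tg.$$
*If $|y(0)|+\|g\|_*$ is small enough, then for $s\le t$*
$$|y(s)|\le C(|y(0)|+\|g\|_*),\qquad\left|\ln\frac{|\zeta(s)|}{|\zeta(0)||Z(s\sigma)|}\right|\le C\Big(|y(0)|+\int_0^sg\Big).$$
*The threshold and $C$ depend only on $\alpha$ and the constants in (2.4).*

*Proof.* We have $\dot y=-2y\,\partial_s\ln|Z(s\sigma)|+O(|n|y^2+g)$ and $|n|\le C\sigma/\langle s\sigma\rangle$. By (2.4),
$$|y(s)|\le C\langle s\sigma\rangle^{-\beta}\Big(|y(0)|+\int_0^s\langle s'\sigma\rangle^\beta(g+|n|y^2)\,ds'\Big).$$
Hence $\sup|y|\le C(|y(0)|+\|g\|_*+\sup y^2)$, and the first bound follows by continuity.

Now multiply the displayed inequality by $|n|$ and integrate. By Fubini's theorem,
$$\int_0^s|n||y|\le C\Big(|y(0)|+\int_0^sg+\sup|y|\int_0^s|n||y|\Big),$$
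and the last term can be absorbed. Since $|\partial_s\ln(|\zeta|/|Z|)|\le2|n||y|+g$, the second bound follows. ∎

## 3 Perturbation Estimates

### 3.1 Set-up

In this section $\omega_0$ is any compactly supported function with values in $[0,1]$. We write $z=e^{-\ell+i\theta}$ and call $\ell$ the *level* of $z$. The initial level of a particle is denoted by $\sigma$. Define
$$m(t,\ell)=-\frac i{2\pi}\int_{|w|>e^{-\ell}}\frac{\omega(t,w)}{\bar w^2}\,d^2w,\qquad F(t,\ell)=\Big|m(t,\ell)-\frac{\mu(t\ell)}t\Big|\quad(\ell\ge0\text{ in }F).$$
The velocity in the moving frame is
$$v(z)=\frac{i\bar z}{2\pi}\int\frac{\omega(w)}{\bar w(\bar z-\bar w)}\,d^2w.$$
The integral over $|w|<2|z|$ is bounded, by scaling. Elsewhere the kernel equals $-\bar w^{-2}+O(|z||w|^{-3})$. This gives the decomposition of [KS, EJ]:
$$|v(t,z)-m(t,\ell)\bar z|\le C|z|,\qquad|\partial_\ell m|\le1. \tag{3.1}$$

Along trajectories we therefore have $|\dot\ell|\le M_0(1+\max(\ell,0))$, where $M_0\ge1$ depends only on an upper bound for $\|\omega_0\|_{L^1}$. From now on $t\le T_0:=1/(8M_0)$. If $\ell(s)\ge0$ for some $s\in[0,t]$, then
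$$|\ell(s')-\ell(s)|\le2M_0t(1+\ell(s))\le\tfrac14(1+\ell(s))\qquad\text{for }s'\in[0,t]. \tag{3.2}$$
Combining (3.2) with $|\mu'|\le C\langle\tau\rangle^{-\beta}$, we see that a particle whose level stays nonnegative satisfies
$$\Big|m(s,\ell(s))-\frac{\mu(s\sigma)}s\Big|\le F(s,\ell(s))+Cs(1+\sigma)\langle s\sigma\rangle^{-\beta}\le F(s,\ell(s))+C. \tag{3.3}$$

Our continuity arguments take place on a compact, shrinking window of levels. For large $L$ and $M=M_0+1$, let
$$I(t)=[\ell_{\rm out}(t),\ell_{\rm in}(t)]=[e^{Mt}-1,\ Le^{-Mt}-1].$$
Note that $\ell_{\rm out}<1$. The endpoints move faster than the particles next to them. Indeed, if $\ell(t)\in I(t)$, then the bound on $\dot\ell$ gives, for $s\le t$,
$$\ell(s)-\ell_{\rm out}(s)\ge t-s,\qquad\ell_{\rm in}(s)-\ell(s)\ge\ell_{\rm in}(t)-\ell(t)+(t-s). \tag{3.4}$$

We also use the standard *stability* of Yudovich solutions, a consequence of compactness and uniqueness. If data with values in $[0,1]$ and a common bounded support converge weak-$*$, then their flows converge locally uniformly. In particular, $m$ converges uniformly for $t\le T_0$ and $\ell$ bounded above, and the averages of $\omega(t)$ over a fixed ball converge.

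### 3.2 Moderate values of $\tau$

Set
$$k(\ell)=1+\int_{e^{-2\ell-1}<|x|<e}\frac{|\omega_0-\mathbf 1_{\mathcal S}|}{|x|^2}\,d^2x.$$
For a density corner $k(\ell)=o(\ell)$, and for a regular corner $k$ is bounded.

**Lemma 3.1.** *With $\Lambda=4M_0$, we have $F(t,\ell)\le Ck(\ell)e^{\Lambda t\ell}$ for $0<t\le T_0$ and $\ell\ge0$. The constant depends only on $M_0$.*

*Proof.* Let $N$ be the supremum of $F(t,\ell)e^{-\Lambda t\ell}/k(\ell)$ over $0<t\le T_0$ and $0\le\ell\le L$. It is finite, since $F\le C(1+\ell)$.

We have $\mu(t\ell)/t=\int_0^\ell\mu'(t\lambda)\,d\lambda$. By (2.1), this is the contribution to $m$ of the arcs $(\Theta_-(t\lambda),\Theta_+(t\lambda))$ on the circles of level $\lambda\in(0,\ell)$. The levels below $0$ contribute $O(1)$ to $m$. By (3.2) and conservation of area, replacing $\omega(t)$ by $\mathbf 1_{\Phi_t(\mathcal S)}$ on the levels $(0,\ell)$ changes $m$ by at most $Ck(\ell)e^{\Lambda t\ell}$.

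It remains to compare $\Phi_t(\mathcal S)$ with the arcs. By (3.1) and (3.2), a particle that is at level $\lambda$ at time $t$ satisfies
$$\Big|\dot\theta-\operatorname{Im}\Big(\frac{\mu(s\lambda)}se^{-2i\theta}\Big)\Big|\le F(s,\lambda)+C\langle t\lambda\rangle.$$
The angular field on the left has Lipschitz constant at most $\lambda$. Its flow maps $(-\alpha/2,\alpha/2)$ onto the arc at level $\lambda$. By Gronwall's inequality, $\Phi_t(\mathcal S)$ and this arc can differ only within the distance
$$D(\lambda)=\int_0^te^{(t-s)\lambda}\big(F(s,\lambda)+C\langle t\lambda\rangle\big)\,ds\le t\big(Nk(\lambda)e^{\Lambda t\lambda}+Ce^{2t\lambda}\big)$$
of the two endpoints. Therefore
$$F(t,\ell)\le Ck(\ell)e^{\Lambda t\ell}+\frac1{2\pi}\int_0^\ell4D\,d\lambda\le\Big(C+\frac{2N}{\pi\Lambda}\Big)k(\ell)e^{\Lambda t\ell}.$$
Since $\Lambda\ge4$, we get $N\le C$, independently of $L$. ∎

### 3.3 All values of $\tau$ for acute angles

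The part $\omega''$ in the next statement is needed only in Section 5.

**Proposition 3.2.** *Let $\alpha$ be acute, and let $\mathcal V$ be an open double cone around $\mathcal L_\alpha$. Suppose that $k(\ell)\le\bar k(\ell)=o(\ell)$ and that $\omega_0=\omega_0'+\omega_0''$, where both parts are nonnegative and are transported by $\Phi_t$. Assume that*
$$\omega_0'=0\ \text{ on }\mathcal V\cap B_{r_0},\qquad\int\omega''(t,z)|z|^{-2}\,d^2z\le Nt^{-1/2}\ \text{ for }t\le T'.$$
*Then for every small $\varepsilon>0$ there is $T_\varepsilon>0$ such that the following hold for $t\le T_\varepsilon$.*

*(a) $tF(t,\ell)\le\varepsilon$ for all $\ell\ge0$. In particular $|m|\le\beta/t$ at all levels.*

*(b) If $x\notin\mathcal V$ has level $\sigma\ge1$, then*
$$\Big|\ln\frac{|\Phi_tx|}{|x|}-\frac\beta2\ln\langle t\sigma\rangle\Big|\le C\big(1+\varepsilon\ln\langle t\sigma\rangle\big).$$

*(c) $\int_{B_r}\omega'(t)\le Cr^2\langle t|\ln r|\rangle^{-3/2}$ for $r\le r_1$.*

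*The constants $C$ and $r_1$ depend only on $\alpha,\mathcal V,r_0,M_0$. The time $T_\varepsilon$ depends in addition on $\varepsilon,\bar k,N,T'$.*

*Proof.* Fix $L$, and suppose that $sF(s,\ell)\le\varepsilon$ for $s\le t$ and $0\le\ell\le\ell_{\rm in}(s)$. This is true for small $t$.

Take a particle with $x\notin\mathcal V$, $\sigma\ge1$ and $\ell(t)\in I(t)$. By (3.1), (3.3) and (3.4), its position satisfies the hypothesis of Lemma 2.2 with
$$Z(0)=x/|x|,\qquad g=C+\min(C\sigma,\varepsilon/s).$$
Splitting the integrals at $s=1/\sigma$, we find $\|g\|_*\le C(t+\sqrt\varepsilon)$ and $\int_0^tg\le C+\varepsilon\ln\langle t\sigma\rangle$. So (b) holds for this particle. Since $\beta>2$, for small $\varepsilon$ we obtain $|\Phi_tx|\ge c\langle t\sigma\rangle^{3/4}|x|$.

By (3.2), this applies to every particle carrying $\omega'$ whose level at time $t$ lies between a large constant and $\ell_{\rm in}(t)$. Those with levels in $[\ell-1,\ell]$ thus come from a ball of radius $Ce^{-\ell}\langle t\ell\rangle^{-3/4}$. Their mass is at most $Ce^{-2\ell}\langle t\ell\rangle^{-3/2}$.

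We sum this bound over the levels beyond $\tau_0/t$, use the bound on $\mu'$ there, and apply Lemma 3.1 up to the level $\tau_0/t$. For $0\le\ell\le\ell_{\rm in}(t)$ and $t$ small, the result is
$$tF(t,\ell)\le Ce^{\Lambda\tau_0}\,t\,\bar k(\tau_0/t)+C\tau_0^{-1/2}+Ct+Nt^{1/2}.$$
Choose first $\tau_0$ and then $T_\varepsilon$ so that the right side is at most $\varepsilon/2$ for $t\le T_\varepsilon$. These choices do not depend on $L$. By continuity the assumption holds up to $T_\varepsilon$. Letting $L\to\infty$ gives (a), (b) and (c). ∎

### 3.4 Proof of Theorem 2

Apply Proposition 3.2 with $\omega''=0$, and let $T=T_{\varepsilon_0}$ for one small $\varepsilon_0$. Fix $t\le T$ and $\varepsilon<\varepsilon_0$. Up to the time $\min(t,T_\varepsilon)$ we use (b). After that time $m$ is bounded, so distances to the tip change by a bounded factor.

Since $\varepsilon$ is arbitrary, $|\Phi_tx|=|x|\,|\ln|x||^{\beta/2+o(1)}$ as $x\to0$ in $\Omega_0$. Hence the preimage of $\Omega(t)\cap B_r$ lies between two sets of the form $\Omega_0\cap B_\rho$ with $\rho=r|\ln r|^{-\beta/2+o(1)}$. Both have area $r^2|\ln r|^{-\beta+o(1)}$. ∎

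## 4 Resolving the Tip

### 4.1 Smooth approximation and the bootstrap

Let $\Omega_0$ have a regular corner, and put $\gamma=\gamma_0/2$. Parametrize each side by the initial level, as $z(t,\sigma)$. Let $\zeta=-\partial_\sigma z$ and $\vartheta=\arg\zeta$, so that $\zeta/z=\partial_\sigma\ell-i\partial_\sigma\theta$.

Equation (1.1) is invariant under spatial dilations. We may therefore assume that $\Omega_0\cap B_3$ is bounded by the two sides alone, and that at $t=0$
$$|\theta_\pm\mp\tfrac\alpha2|+|\vartheta_\pm\mp\tfrac\alpha2|\le\eta e^{-\gamma\sigma},\qquad|\vartheta_\pm(\sigma)-\vartheta_\pm(\sigma')|\le\eta e^{-\gamma\sigma}|\sigma-\sigma'|^\gamma \tag{4.1}$$
for $0\le\sigma\le\sigma'$. Here $\eta$ is small, depending only on $\alpha$.

Choose uniformly bounded open sets $\Omega_0^L$ with $C^{1,\gamma_0}$ boundary that agree with $\Omega_0$ on $\{e^{-2L-1}\le|x|\le2\}$ and converge to $\Omega_0$ in measure. We use the following form of the theorem of [Ch, BC] (see [MB, Chapter 8]). For such a patch, the Lagrangian parametrization of the boundary is nondegenerate and bounded in $C^{1,\gamma_0}$ on bounded time intervals, and $\nabla v$ extends continuously to the boundary from the inside. By interpolation, the parametrization is continuous in time with values in $C^{1,\gamma}$.

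Until Section 4.4 we work with $\Omega_0^L$, and all constants are independent of $L$. Note that $k(\ell)\le C$ for $\ell\le L$. Let $b=\partial_{\bar z}v$, taken from the inside of the patch. Then
$$\dot\zeta=\tfrac i2\zeta+b\,\bar\zeta. \tag{4.2}$$

For $t\le T\le\min(T_0,1/(2\beta))$ and $\ell\in I(t)$, define
$$W(t,\ell)=\langle t\ell\rangle^{-\beta}+e^{-(\ell_{\rm in}(t)-\ell)/2}.$$
Then $W\le2$ and $|\partial_\ell\ln W|\le1/2$. We make three bootstrap assumptions.

- **(H1)** $F(t,\ell)\le t^{-1}|\ln t|^{-\beta/2}$ for $0\le\ell\le\ell_{\rm in}(t)$.
- **(H2)** $|\vartheta-\theta|\le\pi/4$ at every boundary point with level in $I(t)$.

By (3.4), these boundary points all come from the two sides. By (H2), the level increases along each side while it is in the window. So each side crosses the window exactly once, as a graph $\theta=\theta_\pm(\ell)$ with $|\partial_\ell\theta_\pm|\le1$. The patch lies between the two graphs. Regard $f_\pm=e^{-2i\vartheta_\pm}$ as functions of $\ell$.

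- **(H3)** For $\ell,\ell'\in I(t)$ with $|\ell-\ell'|\le1$,
$$|f_+(\ell)-f_-(\ell)|\le QW(t,\ell),\qquad|f_\pm(\ell)-f_\pm(\ell')|\le QW(t,\ell)|\ell-\ell'|^\gamma.$$

The constant $Q\ge4$ will depend only on $\alpha$. For fixed $L$, all three assumptions hold strictly at small times. Summing (H3) over unit steps gives, for all $\ell,\ell'\in I(t)$,
$$|f_\pm(\ell')-f_\pm(\ell)|\le CQW(t,\ell)\,|\ell'-\ell|^\gamma e^{|\ell'-\ell|/2}. \tag{4.3}$$

### 4.2 The velocity gradient inside the patch

The next lemma is a scale-invariant form of the Plemelj–Privalov estimate. It requires no lower bound on the distance between the two sides.

**Lemma 4.1.** *Assume (H2) and (H3) at time $t$. Let $z_1,z_2$ be boundary points whose levels satisfy $|\ell_1-\ell_2|\le J$ and lie in $I(t)$, at distance at least $d\in(0,1]$ from its endpoints. Put $\varrho=|\ell_1-\ell_2|$ if the points are on the same side, and $\varrho=1$ otherwise. Then*
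$$|b(z_1)-b(z_2)|\le C_JQW(t,\ell_1)\,d^{-\gamma}\varrho^\gamma,\qquad|b(z_1)-m(t,\ell_1)|\le CQd^{-\gamma}.$$

*Proof.* Let $U$ be the part of the patch with levels in $I(t)$. Its boundary consists of two graphs $\Gamma_\pm$, which we orient away from the origin, and two circular arcs. For $z\in U$, the Cauchy–Pompeiu formula gives
$$\overline{b(z)}=\frac1{4\pi}\oint_{\partial U}\frac{d\bar w}{w-z}+\frac i{2\pi}\int_{\Omega(t)\setminus U}\frac{d^2w}{(w-z)^2}.$$
On $\Gamma_\pm$ we have $d\bar w=f_\pm\,dw$. Let $f_0=f_+(\ell_1)$. Since $\oint_{\partial U}dw/(w-z)=2\pi i$, we can write
$$4\pi\bar b=2\pi if_0+H_--H_++H_0,\qquad H_\pm(z)=\int_{\Gamma_\pm}\frac{(f_\pm-f_0)\,dw}{w-z}.$$
Here $H_0$ collects the area integral and the integrals of $(d\bar w-f_0\,dw)/(w-z)$ over the arcs.

Let $z$ be any point whose level $\ell\in I(t)$ satisfies $|\ell-\ell_1|\le J+1$. Let $\lambda$ be the distance from $\ell$ to the endpoints of $I(t)$, and put $\lambda_1=\min(\lambda,1)$. Integrating $|w-z|^{-3}$ over the complement of the annulus, and $|w-z|^{-2}$ over its two boundary circles, we get
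$$|zH_0'(z)|\le Ce^{-\lambda}/\lambda_1\le CW(t,\ell)/\lambda_1.$$
The last step uses $\ell_{\rm out}<1$.

Let $\rho_\pm$ be the angular distance from $z$ to $\Gamma_\pm$ on the circle through $z$. Write
$$H_\pm'(z)=\int_{\Gamma_\pm}\frac{f_\pm(w)-f_\pm(\ell)}{(w-z)^2}\,dw+(f_\pm(\ell)-f_0)\int_{\Gamma_\pm}\frac{dw}{(w-z)^2}.$$
For $w\in\Gamma_\pm$ at level $\ell'$, the slope bound gives $|w-z|\ge c|z|(|\ell'-\ell|+\rho_\pm)$ when $|\ell'-\ell|\le1$. Otherwise $|w-z|\ge c\max(|w|,|z|)$. We estimate the first integral with (4.3). The second reduces to endpoint terms, of size $C/(|z|\lambda_1)$. Thus
$$|zH_\pm'(z)|\le C_JQW(t,\ell_1)\big(\rho_\pm^{\gamma-1}+1/\lambda_1\big). \tag{4.4}$$

We treat $H_+$ and $H_-$ separately. In the uniformly bi-Lipschitz coordinates $(\ell,\theta-\theta_\pm(\ell))$, the annulus slit along $\Gamma_\pm$ is a rectangle. The points $z_1,z_2$, approached from $U$, lie in its closure at distance at most $C_J\varrho$ from each other. Move each of them diagonally inward by $h=\frac12\min(\varrho,1)$, and join the new points by a segment. The integral of $\rho_\pm^{\gamma-1}+1/\lambda_1$ along this path is at most
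$$C_J\big(h^\gamma+\ln(1+h/d)\big)\le C_Jd^{-\gamma}\varrho^\gamma.$$
The same path serves for $H_0$. This proves the first estimate.

For the second, take $z_2$ on the same side as $z_1$, one level closer to the middle of $I(t)$. Integrating $dv=\frac i2dz+b\,d\bar z$ along the side and using the first estimate, we obtain
$$v(z_2)-v(z_1)=b(z_1)(\bar z_2-\bar z_1)+O(Qd^{-\gamma}|z_1|).$$
By (3.1), the left side also equals $m(t,\ell_1)(\bar z_2-\bar z_1)+O(|z_1|)$. Since $|z_2-z_1|\ge c|z_1|$, the claim follows. ∎

### 4.3 Closing the bootstrap

Assume (H1)–(H3) on $[0,t]$. We show that they hold strictly at time $t$, provided $t\le T$ and $T$ is small. Below, $C_\alpha$, $J$ and the constants in $\asymp$ depend only on $\alpha$.

**Step 1. Stretching.** Take a boundary particle with $\ell(t)\in I(t)$. By (3.4), Lemma 4.1 applies to it at each time $s<t$ with $d=t-s$. By (3.1), (3.3) and (4.2), both $z$ and $\zeta$ satisfy the hypothesis of Lemma 2.2, with $Z=Z_\pm$ and
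$$g(s)=CQ(t-s)^{-\gamma}+s^{-1}|\ln s|^{-\beta/2}.$$
Because $\beta>2$, we have $\int_0^tg\le CQ\nu(t)$, where $\nu(t)=t^{1-\gamma}+|\ln t|^{1-\beta/2}\to0$. Hence, for $\xi\in\{z,\zeta\}$ and $s\le t$,
$$|\arg\xi(s)-\Theta_\pm(s\sigma)|+\left|\ln\frac{|\xi(s)|}{|\xi(0)||Z_\pm(s\sigma)|}\right|\le C_\alpha\eta e^{-\gamma\sigma}+CQ\nu(t). \tag{4.5}$$
For small $\eta$ and $T$ the right side is less than $\pi/16$. This improves (H2) and gives
$$|z(s)|\asymp|\zeta(s)|\asymp e^{-\sigma}\langle s\sigma\rangle^{\beta/2},\qquad\partial_\sigma\ell(s)\asymp1. \tag{4.6}$$

**Step 2. Wedge products.** Take two boundary particles in the window at time $t$. We assume that they are either on the same side with $\varrho=|\ell_1-\ell_2|\le1$, or on different sides at the same level, with $\varrho=1$.

By (4.6), $\ell_j(s)=\sigma_j-\frac\beta2\ln\langle s\sigma_j\rangle+O(1)$. The map $\sigma\mapsto\sigma-\frac\beta2\ln\langle s\sigma\rangle$ has derivative in $[\frac12,1]$. Hence $|\sigma_1-\sigma_2|\le C_\alpha$, and $|\ell_1(s)-\ell_2(s)|\le J$ for all $s\le t$. On the same side, the whole arc between the particles is in the window, so (4.6) also gives $|\ell_1(s)-\ell_2(s)|\asymp|\sigma_1-\sigma_2|\asymp\varrho$.

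By (4.2), the wedge product satisfies
$$\frac d{ds}\operatorname{Im}(\bar\zeta_1\zeta_2)=\operatorname{Im}\Big(\big(\overline{b(z_1)}-\overline{b(z_2)}\big)\zeta_1\zeta_2\Big).$$
Only the difference of the strains appears, and Lemma 4.1 controls it. Moreover, (3.2) and (3.4) imply
$$\langle s\sigma_1\rangle^\beta W(s,\ell_1(s))\le C\langle t\sigma_1\rangle^\beta W(t,\ell_1(t)).$$
We integrate in time, using $d=t-s$ and (4.6), and divide by $|\zeta_1(t)||\zeta_2(t)|$. This yields
$$\sin(\vartheta_2-\vartheta_1)(t)=P\sin(\vartheta_2-\vartheta_1)(0)+O\big(Qt^{1-\gamma}W(t,\ell_1)\varrho^\gamma\big), \tag{4.7}$$
where
$$P=\frac{|\zeta_1(0)||\zeta_2(0)|}{|\zeta_1(t)||\zeta_2(t)|}\asymp\langle t\ell_1\rangle^{-\beta}.$$
By (4.1), the initial sine is at most $C_\alpha\varrho^\gamma$ in absolute value. Since $|e^{-2i\vartheta_1}-e^{-2i\vartheta_2}|=2|\sin(\vartheta_2-\vartheta_1)|$, assumption (H3) holds with $Q$ replaced by $C_\alpha+CQT^{1-\gamma}$. This is at most $Q/2$ if we fix $Q\ge4C_\alpha$ and then take $T$ small.

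**Step 3. The strain.** Integrate the unit tangent along a side from level $\ell_{\rm in}$ to level $\ell$, and take the component normal to the tangent at level $\ell$. We get
$$|\sin(\theta_\pm-\vartheta_\pm)(\ell)|\le e^{\ell-\ell_{\rm in}}+\int_\ell^{\ell_{\rm in}}|f_\pm(\ell')-f_\pm(\ell)|e^{\ell-\ell'}\,d\ell'. \tag{4.8}$$
By (4.3), this is at most $CQW$. Together with (H3), it gives
$$|\partial_\ell m|=\frac1{2\pi}|\sin(\theta_+-\theta_-)|\le CQW\qquad\text{on }I(t).$$

Let $\ell_*=|\ln t|/(2\Lambda t)$. For $\ell\le\min(\ell_*,\ell_{\rm in})$, Lemma 3.1 gives $F\le Ct^{-1/2}$. For $\ell_*\le\ell\le\ell_{\rm in}$, we integrate the bounds on $\partial_\ell m$ and $\mu'$ from $\ell_*$. In both cases
$$F(t,\ell)\le Ct^{-1/2}+CQ\big(t^{-1}|\ln t|^{1-\beta}+1\big).$$
Since $\beta-1>\beta/2$, this improves (H1) when $T$ is small.

By continuity, (H1)–(H3) hold on $(0,T]$, with $T$ independent of $L$.

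### 4.4 Proofs of Theorem 1 and Corollary 4

*Proof of Theorem 1.* Let $L\to\infty$. The flows converge locally uniformly, by stability. The graphs $\theta_\pm$ are bounded in $C^{1,\gamma}$ on compact ranges of levels, so they converge in $C^1$ to the sides of $\Omega(t)$. The estimates above pass to the limit for $\ell\ge1$, with $W=\langle t\ell\rangle^{-\beta}$.

Below, $o(1)$ denotes a quantity bounded by $C(e^{-\gamma\ell/2}+\nu(t))$. By (3.2), $|t\sigma-t\ell|\le Ct\langle t\ell\rangle$. Also $|Z_\pm'/Z_\pm|\le C/\langle\tau\rangle$. Hence $Z_\pm(t\sigma)=(1+O(t))Z_\pm(t\ell)$, and (4.5) gives
$$\theta_\pm=\Theta_\pm(t\ell)+o(1),\qquad\vartheta_\pm=\Theta_\pm(t\ell)+o(1). \tag{4.9}$$
For two particles on the same side, (4.7) and (4.1) give
$$|f_\pm(\ell)-f_\pm(\ell')|\le o(1)\langle t\ell\rangle^{-\beta}|\ell-\ell'|^\gamma\qquad\text{for }|\ell-\ell'|\le1. \tag{4.10}$$
For particles on different sides, (4.7), (4.5) and (2.2) give
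$$\sin(\vartheta_+-\vartheta_-)=\frac{\sin\alpha+o(1)}{|Z_+(t\ell)||Z_-(t\ell)|}=(1+o(1))\sin2B(t\ell).$$
By (4.8) and (4.10), $\theta_\pm-\vartheta_\pm=o(1)\langle t\ell\rangle^{-\beta}$. Therefore $\sin(\theta_+-\theta_-)=(1+o(1))\sin2B(t\ell)$. Since $|2B-\alpha_\infty|\le|\alpha-\alpha_\infty|<\pi/2$, this and (4.9) prove (iv). Statement (i) follows from Proposition 2.1(a), after decreasing $T$ and $r_0$.

For fixed $t>0$, the bound (4.10) is summable over the levels. So $\vartheta_\pm(\ell)$ has a limit as $\ell\to\infty$, with error at most $C_t\ell^{1-\beta}$. The angle $\theta_\pm$ has the same limit, and by (i) the two limits differ by $\alpha_\infty$.

Consider two points of one side at a small distance $\delta$. If both lie in $B_{\sqrt\delta}$, their tangents differ by at most $C_t|\ln\delta|^{1-\beta}$. Otherwise their levels differ by $O(\sqrt\delta)$, and (4.10) gives the bound $C\delta^{\gamma/2}$. This proves (ii). Finally, (iii) follows from (4.9) by letting $\ell\to\infty$ and then $t\to0$. ∎

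*Proof of Corollary 4.* By Proposition 2.1(c), there is $\alpha\in(\pi/2,\pi)$ with $\beta-1>s$. Take a Jordan domain with a regular corner of angle $\alpha$ and an otherwise smooth boundary. For $0<t\le T$, its image has the required regularity near the tip by Theorem 1(ii), and elsewhere by the theorem of Danchin [D1] stated in the introduction. If $\omega(t,z)$ is this solution in the fixed frame, then $\omega(T-t,\bar z)$ also solves (1.1), and it is the required patch. ∎

## 5 A Density Corner That Does Not Cusp

The idea is to place vorticity of small initial density near $\mathcal L_\alpha$, where the flow will carry it to the tip. In this section $\alpha$ is acute, and all data take values in $[0,1]$ and are supported in $\overline{B_1}$. In particular $M_0$ and $T_0$ are fixed.

Let $D_0\subset B_1$ be a simply connected domain, smooth away from $0$, that coincides with $\mathcal S$ near $0$. By Proposition 3.2, there is $T\le T_0$ such that its strain satisfies $|m|\le\beta/t$ on $(0,T]$. We call a datum *admissible* if it equals $\mathbf 1_{\mathcal S}$ near $0$ and satisfies $|m|\le C_*/t$ on $(0,T]\times\mathbb R$ for some $C_*\ge\beta$.

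**Lemma 5.1.** *Let $\omega_0$ be admissible with constant $C_*$. Let $\omega_0^j=\tilde\omega_0^j+\chi^j$ converge weak-$*$ to $\omega_0$, where both parts are nonnegative and $\tilde\omega_0^j=\mathbf 1_{\mathcal S}$ in a fixed ball about $0$. Suppose that, for some $a\ge1$,*
$$\sup_j\int\frac{\chi^j}{|x|^2}<\infty,\qquad\frac1{2\pi}\int\frac{\chi^j(x)}{|\Phi_t^jx|^2}\,d^2x\le\ln\frac at\quad\text{for }0<t\le T.$$
*Then, for large $j$, we have $|m^j|\le C_*/t+\ln(a/t)+2$ on $(0,T]\times\mathbb R$. In particular, each such $\omega_0^j$ that equals $\mathbf 1_{\mathcal S}$ near $0$ is admissible.*

*Proof.* Proposition 3.2 applies uniformly in $j$. It gives $T_1>0$ such that $|m^j|\le\beta/t$ on $(0,T_1]$. By part (c), $\int_{B_\rho}\tilde\omega^j(T_1)|z|^{-2}\to0$ as $\rho\to0$, uniformly in $j$.

Suppose that the claimed bound holds on $[T_1,t]$ for the levels up to $\ell_{\rm in}$. By (3.1) and (3.4), the particles with level in $I(t)$ have changed their distance to the tip since time $T_1$ by at most a factor $K$, independent of $j$ and $L$. The contribution of $\tilde\omega^j$ to $m^j$ from the levels between $|\ln\rho|$ and $\ell_{\rm in}(t)$ is therefore at most
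$$K^2\int_{B_{K\rho}}\tilde\omega^j(T_1)|z|^{-2}\le\tfrac12,$$
once $\rho$ is fixed small enough. The contribution of $\chi^j$ is at most $\ln(a/t)$. On the levels up to $|\ln\rho|$, stability gives $|m^j-m|\le1/2$ for large $j$.

So the claimed bound holds with $1$ in place of $2$. We conclude by continuity, and then let $L\to\infty$. ∎

**Lemma 5.2.** *Let $D$ be an admissible simply connected domain, smooth away from $0$. Let $t_*\in(0,T]$, and let $\kappa>0$ be small enough that $D=\mathcal S$ in $B_{2\kappa}$. For all small $r$ there is a domain $D'\supset D$ of the same kind such that*
$$D'\setminus D\subset\{r/\kappa<|x|<\kappa\},\qquad|D'\setminus D|\le5\pi r^2,\qquad G_{D'}(t_*,r)>1-\kappa.$$

*Proof.* **Step 1. A fixed point.** Let
$$U=\{2r/\kappa<|x|<\kappa/2\}\setminus\overline{\mathcal S},\qquad\psi(y)=\min\{1,\max(y-1,0)\},$$
and let $\delta>0$ be small. For $0\le\chi\le\mathbf 1_U$, let $\Phi$ be the flow of the datum $\mathbf 1_D+\chi$, and set
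$$\mathcal T\chi(x)=\mathbf 1_U(x)\,\psi\Big(\frac{2r}{|\Phi_{t_*}x|}\Big)\,\psi\Big(\inf_{0<t\le T}\frac{|\Phi_tx|}{\delta rt}\Big).$$
By stability, $\mathcal T$ is a weak-$*$ continuous self-map of a weak-$*$ compact convex set. The Schauder–Tychonoff theorem gives a fixed point $\chi_r$.

The set $\{\chi_r>0\}$ has area at most $4\pi r^2$, and at time $t$ it lies outside $B_{\delta rt}$. So Lemma 5.1 applies as $r\to0$, with $a=e^2/\delta$. For small $r$, the datum $\mathbf 1_D+\chi_r$ is admissible and
$$|m|\le\frac{C_*}t+\ln\frac1{\delta t}+4, \tag{5.1}$$
where $C_*$ is the constant of $D$.

**Step 2. The ball $B_r$ is almost filled.** By (3.2), the particles in $B_r$ at time $t_*$ start in $B_{\kappa/2}$ when $r$ is small. Up to a null set, such a particle carries vorticity $1$ unless one of the following holds:

- (A) $|\Phi_tx|<2\delta rt$ for some $t\le T$;
- (B) $|x|\le2r/\kappa$.

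By (5.1), on each interval $[2^{-n-1}T,2^{-n}T]$ distances to the tip change by at most a factor $C\delta^{-1/2}$, with $C$ independent of $\delta$ and $r$. A particle that satisfies (A) during this interval lies in the ball of radius $C\delta^{1/2}2^{-n}r$ at its end. So the particles of type (A) have total area at most $C\delta r^2$.

Let $\mathcal V_\delta$ be the double cone of aperture $\delta$ around $\mathcal L_\alpha$. The particles of type (B) that start in $B_{\delta r}\cup\mathcal V_\delta$ have area at most $C\delta r^2/\kappa^2$. To the remaining ones we apply Proposition 3.2(b) with the cone $\mathcal V_\delta$, up to a small time independent of $r$, and we use (5.1) afterwards. This gives $|\Phi_{t_*}x|\ge c_\delta\,r|\ln r|^{3/4}>r$ for small $r$. So they do not end in $B_r$.

Choosing first $\delta$ and then $r$ small, we find that the average of $\omega(t_*)$ over $B_r$ exceeds $1-\kappa/2$.

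**Step 3. Passage to a patch.** Fix $r$. We approximate $\mathbf 1_D+\chi_r$ weak-$*$ by indicator functions of domains. They are obtained from $D$ by attaching finitely many thin, disjoint strips of variable width to one side of $\mathcal S$. The strips run along concentric circles in $\{r/\kappa<|x|<\kappa\}$, stop short of the other side, and have their corners rounded.

These domains are simply connected and smooth away from $0$. By Lemma 5.1 with $\chi^j=0$, they are eventually admissible. By stability, they eventually have the other required properties. ∎

*Proof of Theorem 3.* Let $(t_n)$ be a sequence that visits each point of a countable dense subset of $(0,T)$ infinitely often. Starting from $D_0$, apply Lemma 5.2 successively with parameters $t_n,\kappa_n,r_n$, where $\kappa_n\le2^{-n}$.

All modifications after the $n$-th take place in $B_{\kappa_{n+1}}$. By stability, we can choose $\kappa_{n+1}<r_n$ so small that they preserve the inequality $G(t_n,r_n)>1-2\kappa_n$.

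The increasing union $\Omega_0$ of these domains is simply connected, and its boundary is smooth away from $0$. For small $\rho$,
$$|(\Omega_0\Delta\mathcal S)\cap B_\rho|\le\sum_{r_n/\kappa_n<\rho}5\pi r_n^2\le5\pi\rho^2\sum_{r_n/\kappa_n<\rho}\kappa_n^2=o(\rho^2).$$
So $\Omega_0$ has a density corner of angle $\alpha$. The set of times at which $\limsup_{r\to0}G(t,r)=1$ contains every $t_n$. It is a $G_\delta$ set, because $G$ is continuous in $t$. ∎

## 6 Some Questions

### 6.1 Arbitrarily large times

We do not know whether Theorem 1 holds with $T=\infty$. The regularity and the width of the cusp cannot settle this by themselves. Indeed, the mirror image of $\Omega(t)$ has the same regularity and width, and by time reversal it reopens into a corner after time $t$. A proof of global persistence would have to use further information, such as the direction in which the cusp bends.

### 6.2 Right angles

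For $\alpha=\pi/2$ or $3\pi/2$, the solution of (1.2) is the unstable equilibrium $\phi\equiv0$. The bounded part of the velocity gradient should then decide the outcome. The rotating patches of [HTZ] show that some right corners with $C^1$ sides persist. It would be interesting to find a criterion that determines which right corners close and which flatten.
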